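# The space of compact cycles of a Berkovich space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the compact effective cycles of a separated Berkovich space without boundary are parametrized by an analytic space. This is the non-archimedean counterpart of Barlet's theorem, and it holds in every characteristic. We also characterize the compact subsets of this space by specialization to a formal model. In particular, if the ambient space has projective reduction, its cycles of given dimension and degree form a proper space.

## 0. Introduction

The purpose of this article is to construct the cycle space in non-archimedean analytic geometry, with no algebraicity assumption on the ambient space. We then use it to describe equidimensional families over a normal base and to prove a compactness theorem for cycles of bounded degree.

### Barlet's theorem

Let us first recall the complex picture. The effective $d$-cycles of a projective variety are parametrized by its Chow varieties. On an arbitrary complex space there are no Chow coordinates. Barlet nevertheless proved that the compact effective $d$-cycles form a reduced complex space [Bar]. Using a theorem of Bishop [Bis], Lieberman [Lie] and Fujiki [Fuj] then showed that the cycles of bounded volume on a compact Kähler manifold form a compact set.

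Barlet's theorem does not follow formally from the existence of the Douady space of subspaces. One has to exclude, for instance, a sequence of reduced subspaces which converges as a sequence of cycles while visiting infinitely many components of the Douady space. Barlet works with Banach analytic spaces and traces of differential forms, and his proof uses characteristic zero.

### Our main theorem

Let $k$ be a complete, algebraically closed, non-trivially valued non-archimedean field. Let $X$ be a separated $k$-analytic space without boundary, for example a proper one. Following Suslin and Voevodsky [SV], we call *family of cycles* a rule $s\mapsto Z_s$ which, locally and after a proper surjective base change, is a sum of fundamental cycles of flat families (1.5).

Theorem 6.1 provides a separated analytic space $\mathscr C_d(X)$ without boundary, carrying a family of cycles, with the following properties.

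1. For every complete algebraically closed extension $K$ of $k$, the $K$-points of $\mathscr C_d(X)$ are the compact effective $d$-cycles of $X_K$.
2. If $k$ has characteristic zero, $\mathscr C_d(X)$ represents the functor of families of cycles on seminormal spaces. In characteristic $p$ it does so up to finite radicial morphisms, as Chow varieties do.
3. A set of cycles is relatively compact if and only if the cycles stay in a compact part of $X$ and their specializations to a formal model are bounded.

### About our methods

The main point is a boundedness theorem (Theorem 3.1). Let $W$ be a reduced equidimensional subspace of $X$, and let $\widetilde W$ be the special fibre of its closure in a formal model. We prove that a bound on the *cycle* of $\widetilde W$ gives a bound on the *scheme* $\widetilde W$, including its nilpotents and embedded components. The special fibre of the model need not be projective, so Hilbert polynomials are not available.

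We compare two lattices in $\mathscr O_W$. The first is the structure sheaf of the closure, whose reduction is a quotient of a fixed sheaf. The second is the sheaf of power-bounded functions, whose reduction is a reduced algebra. The two reductions have filtrations with the same graded pieces in opposite orders. We bound these pieces one at a time, and the ascending chain condition bounds their number.

It follows that a suitable part of the Douady space maps properly to the set of cycles. We then show that equality of cycles is locally defined by the coefficients of certain characteristic polynomials. Finitely many coefficients suffice, and they provide the charts of $\mathscr C_d(X)$.

### Some applications

We prove that every equidimensional proper family over a normal base, flat or not, is a family of cycles (Theorem 7.1). Thus our definition includes the families considered by Barlet over such a base.

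Suppose next that $X$ has a formal model with projective special fibre, the condition that Li [Li] proposed as a substitute for the Kähler condition. We show that the cycles of given dimension and degree form a proper analytic space (Theorem 7.3). This is the analogue of the theorem of Lieberman and Fujiki.

### Links with earlier work

For Chow varieties and their functor of points we refer to [Ang], [Kol] and [SV]. The non-archimedean Douady space is due to Conrad and Gabber [CG], and António and Porta [AP] prove a derived version; we use its existence. Yu [Yu] proved Gromov compactness for stable maps from curves. To our knowledge, neither the cycle space nor the compactness theorem in arbitrary dimension appears in the non-archimedean literature for non-algebraic spaces.

Several of our tools are borrowed.

- The opposite filtrations attached to two lattices are Jantzen filtrations, closely related to Langton's elementary modifications [Lan].
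- Replacing a flat limit by a reduced scheme finite over it is the idea behind the branchvarieties of Alexeev and Knutson [AK].
- Bounds by ultraproducts go back to van den Dries and Schmidt [vdDS].
- Our scales are modelled on Barlet's, and our quotient construction on Cartan's [Car].
- Cutting out a locus in the base by an ideal of coefficients is a device of Raynaud and Gruson [RG], developed for analytic spaces in [BL2] and [Duc21].

## 1. Reminders, conventions, notation

**1.1. The setting.** We keep the field $k$ and the space $X$ of the introduction, and fix an integer $d\geq 0$. We write $k^\circ$ for the valuation ring and $\tilde k$ for the residue field, and we fix $\varpi\in k$ with $0<|\varpi|<1$.

Analytic spaces are those of [Ber93], and are assumed Hausdorff and strict. Analytic domains are also strict. The space $X$ is good. The boundary of a domain of $X$ is its topological boundary in $X$.

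The letter $K$ always denotes a complete algebraically closed extension of $k$, which may vary. Every point of an analytic space comes from a $K$-point for some $K$. Two points with the same image under a pair of morphisms come from $K$-points with the same image.

**1.2. Proper morphisms.** A morphism is proper if it is topologically proper and has no boundary. We use freely the following facts ([Ber90, §§2.5, 3.3], [Ber93, §1.5]).

- Proper direct images preserve coherent sheaves and Zariski closed subsets.
- A proper morphism with finite fibres is finite.
- A morphism without boundary between affinoid spaces is finite.

For normalization and irreducible components, see [Duc09].

**1.3. Flatness.** We need the following results. For the first three, see [Duc18, §§4.5, 9.2, 10.3, 10.7] and the summary in [Duc21, §1].

(a) A proper morphism to a reduced space is flat over a dense Zariski open subset.

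(b) If $Y\to T$ is flat, then $\dim_yY=\dim_yY_t+\dim_tT$, and every irreducible component of $Y$ has Zariski dense image in a component of $T$. If moreover $Y\to T$ has no boundary, it is open.

(c) Fibre dimension is upper semicontinuous for the Zariski topology. For a flat morphism with fibres of pure dimension $d$, the locus where the fibres are geometrically reduced is Zariski open.

(d) Let $Y\to T$ be quasi-smooth and let $\mathscr F$ be a $T$-flat coherent sheaf on $Y$. Then $\mathscr F$ is locally free on a Zariski open subset which is dense in every fibre [Duc21, Lemme 4.13].

**1.4. Formal models.** Let $U$ be a compact domain of $X$ and let $\mathfrak U$ be an admissible formal model of $U$ [BL1]. Its special fibre $\mathfrak U_s$ is separated and of finite type over $\tilde k$.

If $W$ is a closed analytic subspace of $U_K$, its schematic closure in $\mathfrak U_{K^\circ}$ is admissible. We denote the special fibre of this closure by $\widetilde W$. It has the same dimension as $W$, and its formation commutes with extension of $K$. It is proper if and only if $W$ is proper [Tem00].

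*1.4.1. Flattening.* Let $T$ be compact and let $W\subset U\times T$ be a closed subspace. By [BL2, Theorem 4.1 and §5]:

(a) If $W$ is flat over $T$, there is a model $\mathfrak T$ of $T$ over which the closure of $W$ in $\mathfrak U\times\mathfrak T$ is flat.

(b) If the fibres of $W\to T$ have dimension at most $d$, there is a model $\mathfrak T$ over which the fibres of this closure have dimension at most $d$.

In case (a), and for $t\in T(K)$, the scheme $\widetilde{W_t}$ is the fibre of the closure at the reduction of $t$. In particular it is a locally constant function of $t\in T(K)$.

*1.4.2. Power-bounded functions.* Let $W\subset U_K$ be reduced and of pure dimension $d$. The power-bounded functions form a coherent algebra on the closure of $W$. Its reduction modulo the maximal ideal of $K^\circ$ is reduced and of pure dimension $d$. This follows from the finiteness theorem of Grauert and Remmert, since $K$ is algebraically closed [BGR, §§6.2–6.4, 7.2.6].

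**1.5. Cycles and their families.** A *cycle* of $X_K$ is a finite sum $Z=\sum n_iZ_i$, possibly empty. Here the $n_i$ are positive integers and the $Z_i$ are reduced irreducible closed subspaces of dimension $d$, proper over $K$. We write $|Z|=\bigcup Z_i$.

If $W$ is an analytic space or a scheme of dimension at most $d$, we write $[W]$ for its fundamental $d$-cycle, defined by lengths at the $d$-dimensional components.

A *flat family* over $T$ is a closed subspace of $X\times T$ which is proper and flat over $T$.

Consider a rule assigning a cycle $Z_t$ of $X_K$ to each $K$ and each $t\in T(K)$.

- The rule is an *elementary family* if, locally on $T$, one has $Z_t=\sum_i[W_{i,t}]$ for finitely many flat families $W_i$ with fibres of pure dimension $d$.
- The rule is a *family of cycles* if $T$ has a G-covering by affinoid domains, over each of which the rule becomes elementary after a proper surjective base change.

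The source of such a base change is compact and good. After normalizing, we may assume that it is normal.

**1.6. Bounded classes.** Let $Y$ be a separated $\tilde k$-scheme of finite type. We consider proper closed subschemes of $Y_\kappa$, where $\kappa$ runs through the algebraically closed extensions of $\tilde k$.

A class of such subschemes is *bounded* if all its members are geometric fibres of one closed subscheme of $Y\times N$ which is proper over a scheme $N$ of finite type. By generic flatness, this means that the class lies in a quasi-compact open subset of the Hilbert space of $Y$.

A class of effective $d$-cycles is *bounded* if its multiplicities are bounded and its supports are contained in members of a bounded class of subschemes of dimension at most $d$. The number of components of these cycles is then bounded. The fundamental cycles of a bounded class of subschemes of dimension at most $d$ form a bounded class [EGA, §9.8].

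## 2. Comparing two lattices

Let $\mathfrak m$ be the maximal ideal of $K^\circ$. A *lattice* on a quasi-compact admissible formal $K^\circ$-scheme is a coherent sheaf $M$ without $K^\circ$-torsion. We put $\overline M=M/\mathfrak mM$.

**2.1. Lemma.** *Assume that $|K^\times|=\mathbf R_{>0}$. Let $M$ and $M'$ be lattices with the same generic fibre. There are finite filtrations by coherent subsheaves*
$$\overline M=F^0\supsetneq F^1\supsetneq\dots\supsetneq F^r=0,\qquad 0=G_0\subsetneq G_1\subsetneq\dots\subsetneq G_r=\overline{M'}$$
*and isomorphisms $F^i/F^{i+1}\simeq G_{i+1}/G_i$.*

*Proof.* For $c\in K^\times$ put $\rho=|c|$. The sheaf $N=M\cap cM'$ is coherent. Let $F(\rho)$ be the image of $N$ in $\overline M$, and let $G(\rho)$ be the image of $c^{-1}N$ in $\overline{M'}$.

As $\rho$ increases, $F(\rho)$ increases from $0$ to $\overline M$ and $G(\rho)$ decreases from $\overline{M'}$ to $0$. Both are constant near $0$ and near $\infty$. Put
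$$F(\rho^-)=\bigcup_{\rho'<\rho}F(\rho'),\qquad G(\rho^+)=\bigcup_{\rho'>\rho}G(\rho').$$
Then
$$F(\rho)/F(\rho^-)\simeq N/(N\cap\mathfrak mM+N\cap c\,\mathfrak mM')\simeq G(\rho)/G(\rho^+).\tag{a}$$

The special fibre is noetherian, so $F(\rho')=F(\rho^-)$ for $\rho'<\rho$ close to $\rho$.

We claim that $F(\rho')=F(\rho)$ for $\rho'>\rho$ close to $\rho$. Put $Q=M/N$. The sheaf $Q/\mathfrak mQ$ is flat over the field $K^\circ/\mathfrak m=\varinjlim K^\circ/b$. By [EGA, 11.2.6], $Q/bQ$ is flat over $K^\circ/b$ for some nonzero $b\in\mathfrak m$.

Let $|b|<|a|<1$. By flatness, a local section of $Q$ killed by $a$ lies in $(b/a)Q\subset\mathfrak mQ$. Hence $M\cap a^{-1}cM'\subset N+\mathfrak mM$, which proves the claim.

The symmetric statements hold for $G$. By compactness of closed intervals, $F$ and $G$ are step functions with finitely many jumps, and these jumps are the nonzero quotients in (a). It remains to list them in decreasing order of $\rho$. $\square$

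**2.2. Specialization of cycles.** Let $U$ and $\mathfrak U$ be as in 1.4. For a cycle $Z=\sum n_iZ_i$ supported in $U_K$, put
$$\operatorname{sp}(Z)=\sum n_i[\widetilde{Z_i}].$$
This cycle is nonzero if $Z$ is nonzero.

**2.3. Corollary.** *If $W\subset U_K$ is a proper closed subspace of dimension at most $d$, then $[\widetilde W]=\operatorname{sp}[W]$.*

*Proof.* We may enlarge $K$, and we may compare multiplicities on an affine open subset of $\mathfrak U_{K^\circ}$. Let $A$ be its affinoid algebra.

To a finite $A$-module of dimension at most $d$, attach the $d$-cycle of the reduction of a lattice in it. By Lemma 2.1 this does not depend on the lattice. It is additive in exact sequences, because a lattice induces lattices on submodules and quotients. It vanishes on modules of dimension less than $d$. Now filter the module of functions on $W$ by modules of the form $A/\mathfrak p$. $\square$

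## 3. The boundedness theorem

**3.1. Theorem.** *Let $U$ be a compact domain of $X$ with formal model $\mathfrak U$. Consider a class of closed subspaces $W\subset U_K$ which are proper, reduced and of pure dimension $d$. If the cycles $[\widetilde W]$ form a bounded class, so do the schemes $\widetilde W$.*

**3.2. Comments.** The hypothesis that $W$ is reduced cannot be dropped. When $d>0$, one can add arbitrarily many embedded points without changing the cycle. Even for reduced $W$, the scheme $\widetilde W$ may have multiple and embedded components, and the theorem bounds these.

**3.3. Ultraproducts.** Fix a non-principal ultrafilter on $\mathbf N$; "almost all" refers to it. Let $\kappa$ be the ultraproduct of a sequence of algebraically closed fields $\kappa_n$. It is algebraically closed.

A scheme of finite type, a morphism or a coherent sheaf $E$ over $\kappa$ is defined over a finitely generated subring $A\subset\kappa$. The inclusion of $A$ comes from homomorphisms $A\to\kappa_n$. We thus obtain *specializations* $E_n$, well defined for almost all $n$. A sequence obtained in this way will be called *standard*.

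A nonzero element of $A$ has nonzero image in almost all $\kappa_n$, so we may shrink $\operatorname{Spec}A$ at will. This has two consequences.

*3.3.1.* By generic flatness and constructibility [EGA, §9], specialization of sheaves is exact and detects vanishing. It is compatible with dimension, irreducible components and generic degrees. It preserves and detects reducedness, normality, finiteness and properness.

*3.3.2.* Let $E$ and $G$ be coherent sheaves on a separated $\kappa$-scheme of finite type, and assume that $G$ has proper support. For $i=0,1$, every sequence of elements of $\operatorname{Ext}^i(E_n,G_n)$ is standard.

Indeed, after shrinking $\operatorname{Spec}A$, the local Ext sheaves of degree at most $2$ are flat and commute with base change. They have proper support. After shrinking again, their cohomology groups are finite free and commute with base change. The local-to-global spectral sequence then shows that a basis of $\operatorname{Ext}^i(E,G)$ specializes to a basis for almost all $n$.

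**3.4. Proof of Theorem 3.1.** We proceed in several steps. Put $Y=\mathfrak U_s$. Boundedness is insensitive to extending the fields, so we may assume that $|K^\times|=\mathbf R_{>0}$ for every member of the class.

*3.4.1. Reduction to sequences.* The scheme $Y$ descends to a countable field $\kappa_0$. Up to isomorphism there are only countably many proper families of closed subschemes with a base of finite type over $\kappa_0$. Enumerate them.

If the class is unbounded, choose $\widetilde W_n$ which is not a fibre of any of the first $n$ families. This sequence is not standard, because almost all terms of a standard sequence are fibres of a single family. It is therefore enough to prove that every sequence $(\widetilde W_n)$ in the class is standard.

Fix such a sequence, with fields $\kappa_n$ and ultraproduct $\kappa$. Statements involving $n$ are understood for almost all $n$.

By hypothesis, the support of $\widetilde W_n$ is a union of irreducible components of a standard scheme of dimension $d$. So $(\widetilde W_n)_{\rm red}=V_n$ for a reduced proper subscheme $V\subset Y_\kappa$ of pure dimension $d$. Let $m$ bound the multiplicities of the cycles $[\widetilde W_n]$.

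*3.4.2. The two filtrations.* Apply Lemma 2.1 to the structure sheaf of the closure of $W_n$ and to the sheaf of power-bounded functions. Let $B_n$ be the reduction of the latter. We get filtrations of some length $r_n$,
$$\mathscr O_{\widetilde W_n}=F^0_n\supsetneq F^1_n\supsetneq\cdots,\qquad 0=G_{0,n}\subsetneq G_{1,n}\subsetneq\cdots\subset B_n,$$
with $F^i_n/F^{i+1}_n\simeq G_{i+1,n}/G_{i,n}$.

By 1.4.2, $\operatorname{Spec}B_n$ is reduced, of pure dimension $d$, and finite over $V_n$. The filtrations show that its degree over each component of $V_n$ is at most $m$.

*3.4.3. Maps from a standard sheaf to $B_n$.* Let $E$ be a coherent sheaf on $Y_\kappa$ and let $u_n:E_n\to B_n$ be linear maps. Let $\operatorname{Spec}R$ be an affine open subset of $Y_\kappa$, and let $e_1,\dots,e_N$ generate $E$ on it.

*We claim that the kernel of*
$$R_n[x_1,\dots,x_N]\longrightarrow B_n(\operatorname{Spec}R_n),\qquad x_j\longmapsto u_n(e_{j,n}),\tag{b}$$
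*is standard.*

Let $V'$ be a component of $V$ meeting $\operatorname{Spec}R$, and let $e$ be one of the $e_j$. Let
$$\lambda^\mu+c_{1,n}\lambda^{\mu-1}+\dots+c_{\mu,n}$$
be the characteristic polynomial of $u_n(e_n)$ on $B_n\otimes\kappa_n(V'_n)$. Since $\mu\leq m$, we may take $\mu$ independent of $n$. We first show that the $c_{i,n}$ are standard.

There is a coherent ideal $\mathfrak a$, whose zero set is the complement of $\operatorname{Spec}R$, such that $e$ extends to a morphism $\mathfrak a\to E$. Let $V''$ be the normalized blow-up of $V'$ along $\mathfrak a$, and write $\mathfrak a\mathscr O_{V''}=\mathscr O(-D)$.

If $a$ is a local section of $\mathfrak a_n$, then $a\,u_n(e_n)$ extends to a local section of $B_n$. Hence $a^ic_{i,n}$ is integral over $\mathscr O_{V'_n}$. As $V''_n$ is normal,
$$c_{i,n}\in H^0(V''_n,\mathscr O(iD_n)).$$
Since $V''$ is proper, 3.3.2 shows that $(c_{i,n})$ is standard.

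We have thus found monic polynomials $\chi_j$ over $\kappa(V')$ specializing to the characteristic polynomials of the $u_n(e_{j,n})$. The equations $\chi_j(x_j)=0$ define a finite $\kappa(V')$-scheme. Let $\Sigma\subset\mathbf A^N_R$ be the union of the closures of these schemes as $V'$ varies. It has dimension at most $d$.

The scheme defined by the kernel of (b) is reduced. Each of its components has dimension $d$ and dominates some $V'_n$, and so lies in $\Sigma_n$. This scheme is therefore a reduced union of irreducible components of $\Sigma_n$. It is standard by 3.3.1, which proves the claim.

We record two consequences.

(i) The image of (b) is the specialization of a finite reduced $R$-algebra $C$ of pure dimension $d$, of degree at most $m$ over each component of $V$.

(ii) The sequence $(\ker u_n)$ is standard. Indeed, the map $R^N\to C$ given by the $x_j$ factors through $E$ on $\operatorname{Spec}R$, since it does so after specialization. The kernel of the resulting map specializes to $\ker u_n$. These local kernels glue, because equality of subsheaves can be tested after specialization.

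*3.4.4. Each step of the filtrations is standard.* Let $J_{i,n}\subset\mathscr O_{Y_{\kappa_n}}$ be the inverse image of $F^i_n$. We show by induction on $i$ that, as long as $i\leq r_n$ for almost all $n$, the ideals $J_{i,n}$ and the sheaves $G_{i,n}$ are standard. This is clear for $i=0$.

Assume that they come from $J_i$ and $G_i$, and that $i<r_n$. The quotient $G_{i+1,n}/G_{i,n}$ is isomorphic to $J_{i,n}/J_{i+1,n}$. Pulling $G_{i+1,n}$ back along the surjection from $J_{i,n}$ gives an extension of $J_{i,n}$ by $G_{i,n}$. The support of $G_i$ lies in $V$. By 3.3.2, this extension is the specialization of an extension
$$0\to G_i\to E\to J_i\to0.$$

By construction there are surjections $u_n:E_n\to G_{i+1,n}\subset B_n$, and $\ker u_n$ maps isomorphically onto $J_{i+1,n}$. By 3.4.3 (ii), these kernels come from a subsheaf $E'\subset E$. We take $G_{i+1}=E/E'$, and we take for $J_{i+1}$ the image of $E'$ in $J_i$. Note that $G_i\subsetneq G_{i+1}$.

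*3.4.5. The induction stops.* Otherwise we obtain an infinite strictly increasing chain $(G_i)$. Fix an affine open subset $\operatorname{Spec}R$ of $Y_\kappa$. Applying 3.4.3 (i) to increasing sets of generators, we get inclusions $G_i(\operatorname{Spec}R)\subset C_i$, where $(C_i)$ is an increasing chain of finite reduced $R$-algebras.

These algebras have pure dimension $d$ and bounded generic degrees over $V$. Their total rings of fractions are therefore all equal from some index $i_0$ on. So every $C_i$ lies in the normalization of $C_{i_0}$, which is a finite $R$-module. Hence $(G_i)$ is stationary on $\operatorname{Spec}R$. Finitely many such open subsets cover $Y_\kappa$, which gives a contradiction.

There is thus an integer $r$ with $r_n=r$ for almost all $n$. The ideal of $\widetilde W_n$ is $J_{r,n}$, which is standard. $\square$

## 4. A parameter space for cycles

**4.1. The Douady space.** We use the following theorem of Conrad and Gabber [CG]; see also [AP].

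*For a separated rigid space $X$, the functor which sends a rigid space $T$ to the set of closed subspaces of $X\times T$ that are proper and flat over $T$ is representable by a rigid space $H$.*

We need to relate $H$ to formal models.

**4.2. Formal charts.** Let $U$ and $\mathfrak U$ be as in 1.4. The Hilbert functor of $\mathfrak U/\varpi^n$ is a separated algebraic space $\mathfrak H_n$, locally of finite presentation over $k^\circ/\varpi^n$ ([Art], [Stacks, Tag 0D01]).

An affine scheme étale over $\mathfrak H_1$ lifts uniquely to all the $\mathfrak H_n$. Passing to the limit and then to the generic fibre, we get an affinoid space $T$ with a flat family. We call it a *chart*.

Let $W\subset U_K$ be a proper closed subspace. Its closure defines compatible points of the $\mathfrak H_n$ with values in $K^\circ/\varpi^n$. These rings are strictly henselian. So if the point $\widetilde W$ lies in the image of the given étale scheme, $W$ is the fibre at a $K$-point of the corresponding chart. In particular:

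*4.2.1.* If the schemes $\widetilde W$ form a bounded class, the subspaces $W$ are fibres of finitely many charts.

**4.3. Lemma.** *The space $H$ is the rigid space attached to a separated analytic space without boundary, still denoted $H$. The set $H(K)$ is the set of proper closed subspaces of $X_K$.*

*Proof.* Two flat families over affinoid spaces $T$ and $T'$ lie over a common compact domain $U$. Choose flat models over $\mathfrak T$ and $\mathfrak T'$, as in 1.4.1 (a). Since the $\mathfrak H_n$ are separated, the locus where these models coincide is a closed formal subscheme of $\mathfrak T\times\mathfrak T'$.

A flat model over an admissible base, or over $K^\circ$, is the closure of its generic fibre. Hence the generic fibre of this locus is $T\times_HT'$, and it contains every pair of $K$-points with equal fibres. Thus $H$ is separated, and its $K$-points are determined by their fibres. Every proper closed subspace occurs, by 4.2.

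We now check the valuative criterion for the adic space attached to $H$. Let $K^+$ be an open valuation ring with $k^\circ\subset K^+\subset K^\circ$, and let $W\subset X_K$ be proper. Choose compact domains $U\subset U'$, with $W\subset U_K$ and $U$ in the interior of $U'$. Choose a model $\mathfrak U'$ in which $U$ corresponds to an open subset $\mathfrak U$. The closure of $\mathfrak U_s$ in $\mathfrak U'_s$ is proper [Tem00, Theorem 4.1].

The schematic closure of $\widetilde W$ in $\mathfrak U'_s\otimes K^+/\mathfrak m$ is therefore proper and flat. It is finitely presented by [RG, I.3.4.7]. It defines a point of the Hilbert space with values in the strictly henselian ring $K^+/\mathfrak m$, and this point lifts to an affine étale scheme as in 4.2.

The $K^\circ$-point given by $W$ lifts compatibly to the corresponding formal scheme. Its coordinates lie in $K^+$, since their reductions lie in $K^+/\mathfrak m$. This extends the given $K$-point to $\operatorname{Spa}(K,K^+)$.

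So $H$ is partially proper. It is therefore taut and comes from a Hausdorff analytic space [Hub, §§1.3, 5.1, 8.3]. This space has no boundary by Temkin's criterion [Tem04]. $\square$

**4.4. The space $P$.** Consider the points of $H$ whose geometric fibre is nonempty, reduced and of pure dimension $d$. Let $H_d$ be their Zariski closure, with its reduced structure.

**4.5. Lemma.** *All fibres of the universal family over $H_d$ are nonempty and of pure dimension $d$. They are geometrically reduced over a dense Zariski open subset.*

*Proof.* Let $H'$ be an irreducible component of $H_d$. By 1.3 (b) and properness, every irreducible component of the family over $H'$ surjects onto $H'$. In particular the fibres are nonempty, and there are finitely many such components.

Suppose one of them has dimension $\dim H'+e$. Its intersection with the others has smaller dimension. So over a dense Zariski open subset of $H'$, the fibres have a component of dimension $e$. The definition of $H_d$ forces $e=d$.

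By 1.3 (b), all fibres are of pure dimension $d$. The last assertion follows from 1.3 (c) and properness. $\square$

Let $P_r$ be the normalization of the $r$-th power of $H_d$, and put $P=\coprod_{r\geq0}P_r$. This space is normal, separated and without boundary. It carries the elementary family
$$h\longmapsto Z_h=[W_{h_1}]+\dots+[W_{h_r}],$$
where the $h_i$ are the images of $h$ in $H_d$. Every cycle of $X_K$ is of the form $Z_h$ with $h\in P(K)$.

**4.6. Proposition.** *Let $U$ be a compact domain of $X$ with model $\mathfrak U$, and let $\mathcal B$ be a bounded class of $d$-cycles on $\mathfrak U_s$. The points of $P$ whose cycle lies over the interior of $U$ and specializes into $\mathcal B$ form a relatively compact subset.*

*Proof.* Let $h$ be such a $K$-point. The cycles $\operatorname{sp}[W_{h_i}]$ are nonzero and their sum lies in $\mathcal B$. So $r$ is bounded, and these cycles form a bounded class.

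Near $h_i$ the universal family lies over $U$. By Lemma 4.5 and 1.4.1, there is a point $h'_i\in H_d(K)$ near $h_i$ such that $W_{h'_i}$ is reduced and $\widetilde{W_{h'_i}}=\widetilde{W_{h_i}}$. By Corollary 2.3, the cycle of this scheme is $\operatorname{sp}[W_{h_i}]$.

Theorem 3.1 now shows that the schemes $\widetilde{W_{h_i}}$ form a bounded class. By 4.2.1 the points $h_i$ lie in a compact subset of $H_d$. We conclude because normalization is finite. $\square$

**4.7. Corollary.** *Let $(Z_t)$ be an elementary family on a space $T$ and let $C\subset T$ be compact. Consider the $K$-points $h$ of $P$ such that $Z_h\leq Z_t$ for some $K$-point $t$ above $C$. Their images form a relatively compact subset of $P$.*

*Proof.* Cover $C$ by finitely many affinoid domains on which the family is a sum of flat families. These all lie over the interior of a compact domain $U$. By 1.4.1 (a) and Corollary 2.3, the cycles $\operatorname{sp}(Z_t)$ form a bounded class. So do the effective cycles below them. $\square$

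## 5. Scales and coefficients

Let $\mathbf D$ be the closed unit polydisc of dimension $d$, with coordinates $x=(x_1,\dots,x_d)$.

**5.1. Definition.** A *scale* is a pair $\sigma=(U,\pi)$, where $U$ is an affinoid domain of $X$ and $\pi:U\to\mathbf D$ is a morphism, both defined over $k$.

The scale is *adapted* to a cycle $Z$ of $X_K$ if the image of $|Z|$ in $X$ avoids the relative boundary $\partial(U/\mathbf D)$. In that case $|Z|\cap U_K\to\mathbf D_K$ has no boundary and is therefore finite.

A finite set of scales *detects* $Z$ if each of them is adapted to $Z$ and every component of $Z$ meets one of the corresponding domains $U_K$.

**5.2. Lemma.** *Every cycle of $X_K$ is detected by a finite set of scales.*

*Proof.* Let $Z_1$ be a component of $Z$. We construct a scale which is adapted to $Z$ and meets $Z_1$. The issue is that the scale must be defined over $k$.

Choose an affinoid domain of $X$ and a rational domain $U_0$ in its interior, such that $Z_1$ meets $U_{0,K}$. Embed $U_0$ as a closed subspace of a unit polydisc. By approximation, we may use functions defined on an open neighbourhood $O$ of $U_0$.

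The reduction of the affinoid space $|Z|\cap U_{0,K}$ has dimension $d$ and is finite over the reduction of that polydisc. As $\tilde k$ is infinite, some linear projection defined over $\tilde k$ makes it finite over $\mathbf A^d$. Lift this projection to $\pi_0:O\to\mathbf A^{d,\rm an}$. Then $|Z|\cap U_{0,K}$ is finite over $\mathbf D_K$ [BGR, 6.3.5].

In particular $\pi_0$ has a zero on $Z_1\cap U_{0,K}$. Let $\xi\in U_0$ be its image. The zeros of $\pi_0$ on $|Z|$ which lie above $\xi$ are finite in number. They are isolated among the zeros on $|Z|\cap O_K$, because local dimension can be computed on an analytic domain.

Above a compact neighbourhood of $\xi$, the other zeros therefore form a compact set whose image misses $\xi$. So $\xi$ has an affinoid neighbourhood $U'\subset O$ such that $\pi_0$ has no zero on $|Z|$ above $\partial U'$. By compactness, $\max_i|\pi_{0,i}|>|\delta|$ on that part of $|Z|$, for some $\delta\in k^\times$.

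Take $U=U'\cap\{|\pi_{0,i}|\leq|\delta|\text{ for all }i\}$ and $\pi=\pi_0/\delta$. Then $\partial(U/\mathbf D)\subset U\cap\partial U'$, so this scale has the required properties. $\square$

**5.3. Characteristic polynomials.** Let $\sigma=(U,\pi)$ be adapted to $Z$, and let $f$ be a function on $U_K$. The function field of each component of $|Z|\cap U_K$ is a finite extension of $\operatorname{Frac}K\langle x\rangle$.

Take the characteristic polynomial of $f$ on each of these fields, raise it to the multiplicity of the component, and multiply. We obtain a monic polynomial
$$\chi_{\sigma,f}(Z)\in K\langle x\rangle[\lambda].$$
Its degree $\deg_\sigma Z$ does not depend on $f$, and it is positive exactly when $|Z|$ meets $U_K$. By the *coefficients* of $\chi_{\sigma,f}(Z)$ we mean the coefficients of the monomials $x^\alpha\lambda^i$. They lie in $K$.

**5.4. Lemma.** *Suppose that a finite set of scales detects both $Z$ and $Z'$. If $\chi_{\sigma,f}(Z)=\chi_{\sigma,f}(Z')$ for every $\sigma=(U,\pi)$ in this set and every $f\in\mathscr O(U)$, then $Z=Z'$.*

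*Proof.* It suffices to show that $Z$ and $Z'$ agree on each $U_K$. Let $A$ be the algebra of $(|Z|\cup|Z'|)\cap U_K$, and let $L$ be an algebraic closure of $\operatorname{Frac}K\langle x\rangle$. Each of the two cycles determines, and is determined by, a multiset of $K\langle x\rangle$-homomorphisms $A\to L$.

The $K\langle x\rangle$-submodule of $A$ generated by $\mathscr O(U)$ is dense. As $A$ is a finite module, this submodule is closed, and hence equal to $A$. Since $k$ is infinite, some $f\in\mathscr O(U)$ separates the finitely many homomorphisms $A\to L$. The roots of $\chi_{\sigma,f}$ then determine the multiset. $\square$

In the next two lemmas, $T$ is a good normal space with an elementary family $(Z_t)$. Being adapted to $Z_t$, or detecting $Z_t$, depends only on the point of $T$ underlying $t$.

**5.5. Lemma.** *The locus in $T$ where a scale $\sigma=(U,\pi)$ is adapted is open. On this locus $\deg_\sigma Z_t$ is locally constant. For $f\in\mathscr O(U\times T)$, the coefficients of $\chi_{\sigma,f(\cdot,t)}(Z_t)$ are analytic functions of $t$ on this locus.*

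*Proof.* We may assume that $Z_t=[W_t]$ for one flat family $W$. Openness follows from the properness of $W\to T$ and the compactness of $\partial(U/\mathbf D)$.

Assume now that $T$ is affinoid and connected, and that $\sigma$ is everywhere adapted. Then $W\cap(U\times T)$ is finite over $\mathbf D\times T$. Its algebra $M$ is a finite module over the normal domain $R=\mathscr O(T)\langle x\rangle$, and it is flat over $T$.

The characteristic polynomial $\chi$ of $f$ on $M\otimes\operatorname{Frac}R$ has coefficients integral over $R$. Hence $\chi\in R[\lambda]$.

Let $t\in T(K)$. By 1.3 (d), $M$ is free at the image of the Gauss point of the fibre $\mathbf D_K$. So $\chi$ specializes at $t$ to the characteristic polynomial of $f$ on $M_t\otimes\operatorname{Frac}K\langle x\rangle$. This is $\chi_{\sigma,f(\cdot,t)}([W_t])$. $\square$

**5.6. Lemma.** *The locus in $T$ where a given finite set of scales detects $Z_t$ is open.*

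*Proof.* Let $t_0$ be a point of this locus. Choose a compact neighbourhood $T_0$ of $t_0$ on which all the scales are adapted. By Corollary 4.7, a compact subset $C\subset P_1$ contains points representing all the components of the cycles $Z_t$ for $t$ above $T_0$.

The condition $|Z_h|\subset|Z_t|$ defines a closed subset of $T\times P_1$. Indeed, its complement is the image of an open subset of the universal family, and this family is flat without boundary (1.3 (b)). Let $\Sigma$ be the part of this closed subset lying above $T_0$ and $C$. It is compact.

Let $\Sigma^+\subset\Sigma$ be the subset where one of the scales is adapted to $Z_h$ with positive degree. It is open by Lemma 5.5. It contains all points of $\Sigma$ above $t_0$, since $|Z_h|$ is there a nonempty union of components of $Z_{t_0}$.

The image of $\Sigma\setminus\Sigma^+$ in $T_0$ is thus compact and misses $t_0$. Outside this image the scales detect $Z_t$. $\square$

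**5.7. Proposition.** *Let $T$ and $T'$ be good normal spaces with elementary families $(Z_t)$ and $(Z'_{t'})$. The condition $Z_t=Z'_{t'}$ defines a Zariski closed subset of $T\times T'$.*

*Proof.* Given a point of $T\times T'$, choose scales which detect the sum of the two cycles at this point. They detect each of them, and by Lemma 5.6 they still do so nearby. By Lemmas 5.4 and 5.5, the condition is there the vanishing of the ideal generated by the coefficients of the polynomials $\chi_{\sigma,f}(Z_t)-\chi_{\sigma,f}(Z'_{t'})$. $\square$

## 6. The cycle space

Recall that a reduced ring is *seminormal* if every solution of $b^2=c^3$ has the form $(b,c)=(a^3,a^2)$ [Swa]. The element $a$ is then unique. We call a space seminormal if its affinoid algebras are.

**6.1. Theorem.** *Let $X$ be a separated $k$-analytic space without boundary. There is a separated seminormal $k$-analytic space $\mathscr C=\mathscr C_d(X)$ without boundary, together with a family of cycles on $\mathscr C$, with the following properties.*

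1. *For every $K$, the family identifies $\mathscr C(K)$ with the set of cycles of $X_K$.*
2. *For every family of cycles on a space $S$, there is a reduced closed subspace $\Gamma\subset S\times\mathscr C$, finite over $S$, whose $K$-points are the pairs $(s,Z_s)$.*
3. *If $k$ has characteristic zero and $S$ is seminormal, pullback is a bijection from $\operatorname{Hom}(S,\mathscr C)$ to the set of families of cycles on $S$.*
4. *A subset of $\mathscr C$ is relatively compact if and only if its cycles lie over the interior of a compact domain $U$ and their specializations to some model of $U$ form a bounded class.*

**6.2. Comments.**

*6.2.1.* The morphism $\Gamma\to S$ in (2) is finite and bijective on $K$-points for all $K$, so it is radicial. Suppose that $k$ has characteristic $p$ and that $S$ is reduced and affinoid. Then $\mathscr O(\Gamma)^{p^e}\subset\mathscr O(S)$ for some $e$. The classifying map thus becomes a morphism after a power of Frobenius.

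*6.2.2.* Two spaces satisfying (1) and (2) are related by a correspondence which is finite, radicial and surjective over both. In characteristic zero, (3) determines $\mathscr C$ up to unique isomorphism.

*6.2.3.* As with Barlet's reduced cycle space, a family is determined by its values at points. We make no assertion about infinitesimal families, or about spaces $X$ with boundary.

**6.3. Proof of Theorem 6.1.** Let $R\subset P\times P$ be the reduced closed subspace defined by $Z_h=Z_{h'}$ (Proposition 5.7). Its projections to $P$ are topologically proper by Corollary 4.7. They have no boundary because $P$ has none. So they are proper. We construct $\mathscr C$ as the quotient of $P$ by $R$.

*6.3.1. The topological quotient.* The map from the topological space of $P\times P$ to the square of that of $P$ is proper. Hence $R$ induces a closed equivalence relation on the locally compact space $P$, and the saturation of every compact subset is compact. It follows that the quotient $Q$ is locally compact Hausdorff and that the quotient map $q:P\to Q$ is proper [Bou, I, §10].

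*6.3.2. Local coordinates.* Let $z\in Q$, and choose a finite set of scales detecting a cycle which represents $z$. The locus $\Omega\subset P$ where these scales detect $Z_h$ is saturated. It is open by Lemma 5.6.

The coefficients of the $\chi_{\sigma,f}$, for $f\in\mathscr O(U)$, are $R$-invariant analytic functions $\varphi_\alpha$ on $\Omega$. By Lemma 5.4, the equations $\varphi_\alpha(h)=\varphi_\alpha(h')$ define $R$ as a subset of $\Omega\times\Omega$.

Let $C\subset q(\Omega)$ be a compact neighbourhood of $z$, with interior $C^\circ$. The compact set $q^{-1}(C)$ is covered by finitely many affinoid domains of $\Omega$. By noetherianity, finitely many of the equations define $R$ on the products of these domains.

We obtain a morphism $\varphi:\Omega\to\mathbf A^{N,\rm an}$ such that two $K$-points above $C$ have the same image if and only if they have the same cycle. In particular $\varphi$ induces a continuous injection $C\to\mathbf A^{N,\rm an}$.

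Let $O$ be the complement of the compact set $\varphi(C\setminus C^\circ)$, and put $P'=q^{-1}(C^\circ)$. By injectivity,
$$P'=q^{-1}(C)\cap\varphi^{-1}(O).$$
Hence $\varphi:P'\to O$ is topologically proper. Since $P'$ is open in $P$, this morphism has no boundary. It is therefore proper.

*6.3.3. Local quotients.* Put $R'=R\cap(P'\times P')$. The two composites $R'\rightrightarrows P'\to O$ are equal to one proper morphism $\psi$. So
$$\mathscr A=\ker\big(\varphi_*\mathscr O_{P'}\rightrightarrows\psi_*\mathscr O_{R'}\big)$$
is a coherent $\mathscr O_O$-algebra. Let $\mathscr C'$ be the corresponding finite space over $O$. It is reduced and has no boundary.

The morphism $P'\to\mathscr C'$ is proper and $R'$-invariant. The functions on a domain of $\mathscr C'$ are exactly the invariant functions on its inverse image; this can be checked after finite pushforward to $O$. In particular no nonzero function vanishes on the Zariski closed image of $P'$, so $P'\to\mathscr C'$ is surjective.

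Since $\varphi$ factors through $\mathscr C'$, the fibres of $P'(K)\to\mathscr C'(K)$ are exactly the equivalence classes. Thus the topological space of $\mathscr C'$ is $C^\circ$, and $\mathscr C'(K)$ is the set of cycles above $C^\circ$.

The space $\mathscr C'$ is seminormal. Indeed, if $b$ and $c$ are invariant and $b^2=c^3$, the function $a$ exists because $P'$ is normal. It is invariant by uniqueness, because $R'$ is reduced.

*6.3.4. Gluing.* Take an open subset of $\mathscr C'$ and an invariant morphism from its inverse image to a good space. This morphism factors through a continuous map on the open subset. Locally the map takes values in an affinoid domain, whose functions pull back to invariant functions. So the factorization is a morphism, and it is unique.

The spaces $\mathscr C'$ are therefore canonically isomorphic on overlaps. They glue to a space $\mathscr C$ with underlying topological space $Q$, and $q:P\to\mathscr C$ is a proper surjective morphism. The diagonal of $\mathscr C$ has closed image, namely $(q\times q)(R)$, so $\mathscr C$ is separated.

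Assertion (1) holds by construction. The resulting rule on $\mathscr C$ is a family of cycles, because it is elementary on $P$.

*6.3.5. Proof of (2).* The assertion is G-local on $S$. We may thus assume that $S$ is affinoid and that the family becomes elementary on a normal space $T$ which is proper and surjective over $S$.

The locus $\Gamma_T\subset T\times P$ where $Z_t=Z_h$ is Zariski closed by Proposition 5.7, and compact by Corollary 4.7. It is therefore proper over $T$, and so over $S$. As $\mathscr C$ is separated, $\Gamma_T\to S\times\mathscr C$ is proper.

Its image $\Gamma$ is Zariski closed and has the required $K$-points. It is compact, has no boundary over $S$, and has finite fibres over $S$. It is thus finite over $S$.

*6.3.6. Proof of (3).* In characteristic zero, the finite morphism $\Gamma\to S$ induces, over each affinoid domain of $S$, a bijection on prime spectra with trivial residue field extensions. Since $\Gamma$ is reduced and $S$ is seminormal, it is an isomorphism [Swa].

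So every family on $S$ comes from a morphism to $\mathscr C$. The morphism is unique because $S$ is reduced. Conversely, the pullback of the family on $\mathscr C$ is a family, since it is elementary on $S\times_{\mathscr C}P$.

*6.3.7. Proof of (4).* The condition is sufficient by Proposition 4.6. It is necessary because $q$ is proper and, as in the proof of Corollary 4.7, the cycles above a compact subset of $P$ satisfy it. $\square$

## 7. Applications

Our first application shows that flatness plays no role over a normal base.

**7.1. Theorem.** *Let $S$ be a connected normal affinoid space. Let $Y\subset X\times S$ be a reduced irreducible closed subspace, proper and surjective over $S$, all of whose fibres have dimension $d$. Let $S^\circ$ be a dense Zariski open subset over which $Y$ is flat.*

*There is a family of cycles on $S$ with $Z_s=[Y_s]$ above $S^\circ$ and $|Z_s|\subset Y_s$ everywhere. In characteristic zero it is given by a morphism $S\to\mathscr C_d(X)$.*

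*Proof.* The condition $|Z_h|\subset Y_s$ is Zariski closed on the normal space $S\times P$. To see this, choose locally a set of scales detecting $Z_h$. The condition says that $\chi_{\sigma,f(\cdot,s)}(Z_h)$ is a power of $\lambda$ for every $f\in\mathscr O(U\times S)$ vanishing on $Y$. Lemma 5.5 now applies.

The image $\Delta$ of this locus in $S\times\mathscr C$ is Zariski closed. Its geometric fibres over $S$ have countably many $K$-points, so they have dimension $0$. Hence $\dim\Delta\leq\dim S$.

Let $\Gamma^\circ\subset S^\circ\times\mathscr C$ be the graph of the family $s\mapsto[Y_s]$, given by Theorem 6.1 (2). It has pure dimension $\dim S$, so it is a union of irreducible components of the part of $\Delta$ above $S^\circ$. A nonempty Zariski open subset of an irreducible space is dense and irreducible [Duc21, §1.10 and Lemme 1.11]. Hence the closure $\Gamma$ of $\Gamma^\circ$ is a union of irreducible components of $\Delta$.

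Choose a compact domain $U$ whose interior contains the image of $Y$, and apply 1.4.1 (b) to $Y$. The schemes $\widetilde{Y_s}$ are closed subschemes of the fibres of a single proper family, with base of finite type and fibres of dimension at most $d$. Their cycles therefore form a bounded class. By Theorem 6.1 (4), $\Gamma$ is compact. It is thus finite over $S$.

Give $\Gamma$ its reduced structure. Its algebra is torsion-free over the normal domain $\mathscr O(S)$, and generically it is a purely inseparable field extension. So $\Gamma\to S$ is radicial and surjective, and $\Gamma$ defines a rule $s\mapsto Z_s$. This rule is elementary on $\Gamma\times_{\mathscr C}P$, which is proper and surjective over $S$. $\square$

**7.2. Projective reduction.** Assume now that $X$ has a formal model $\mathfrak X$ with projective special fibre, and fix an ample line bundle $L$ on $\mathfrak X_s$. We do not assume that $L$ lifts to $\mathfrak X$, and $X$ need not be algebraic. The *degree* of a cycle $Z$ is the integer $L^d\cdot\operatorname{sp}(Z)$.

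**7.3. Theorem.** *The degree is locally constant on $\mathscr C_d(X)$. For every integer $\delta$, the cycles of degree $\delta$ form a proper $k$-analytic space. In particular, all connected components of $\mathscr C_d(X)$ are proper, and there are finitely many in each degree.*

*Proof.* Consider a flat family over a connected affinoid space, with a flat model as in 1.4.1 (a). The special fibre of the model of the base is connected, so the Hilbert polynomial of $\widetilde{W_t}$ is constant. By Corollary 2.3 the degree is locally constant on $P$, and hence on $\mathscr C_d(X)$.

The effective $d$-cycles of degree $\delta$ on the projective scheme $\mathfrak X_s$ form a bounded class, by the theory of Chow coordinates [Kol, I.3]. By Theorem 6.1 (4), the part of $\mathscr C_d(X)$ of degree $\delta$ is compact. It is separated and has no boundary, so it is proper. $\square$

**7.4. Corollary.** *In the situation of 7.2, the reduced closed subspaces $W\subset X_K$ of pure dimension $d$ and degree at most $\delta$ are fibres of a single flat family over a $k$-affinoid space. The schemes $\widetilde W$ have only finitely many Hilbert polynomials.*

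*Proof.* Combine the boundedness of cycles of bounded degree on $\mathfrak X_s$ with Theorem 3.1 and 4.2.1. $\square$

**7.5. Comments.** Let $X$ and $X'$ have projective reduction, with $X$ reduced and equidimensional. Applying the corollary to $X\times X'$, we find that the morphisms $X\to X'$ whose graphs have bounded degree lie on finitely many irreducible components of the Douady space. For automorphisms, this is the non-archimedean form of the boundedness statement used by Lieberman [Lie] on compact Kähler manifolds.
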